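\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\bR}{\mathbb R}
\newcommand{\bP}{\mathbb P}
\newcommand{\cX}{\mathcal X}
\newcommand{\Xr}{X_0^{\rm reg}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Gromov--Hausdorff limits of cscK metrics]{On degenerations of constant scalar curvature K\"ahler metrics---\\ Gromov--Hausdorff limits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
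We study constant scalar curvature K\"ahler metrics on projective manifolds degenerating to a klt variety, in any dimension. If the entropy stays bounded, a subsequence converges in the Gromov--Hausdorff sense to a singular cscK space homeomorphic to that variety. Its tangent cones are metric cones, and its metric and algebraic singular sets agree. No bound on the Ricci curvature is assumed.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about constant scalar curvature K\"ahler (cscK) metrics on a family of manifolds whose complex structure degenerates. Chen and Cheng \cite{CC} showed that on a fixed manifold a cscK metric is controlled by its entropy. Their key idea is to compare with an auxiliary Monge--Amp\`ere equation built from the unknown metric. When the manifold acquires singularities the curvature is no longer bounded, so their conclusion cannot survive. We use their idea to obtain what can survive: a Cheeger--Colding theory, and the identification of the metric limit with the algebraic one.

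By a \emph{klt degeneration} we mean a normal subvariety $\cX\subset\bP^N\times\mathbb D$, flat over the disc $\mathbb D$ with connected fibers $X_t$ of dimension $n\geq2$, such that $K_{\cX}$ is $\mathbb Q$-Cartier, $X_t$ is smooth for $t\neq0$, and $X_0$ is a normal variety with klt singularities. Let $\omega$ be the restriction of the Fubini--Study form to the fibers. The problem we address is the following.

\begin{ques}\label{q}
Suppose cscK metrics on $(X_{t_i},[\omega])$, $t_i\to0$, converge smoothly over $\Xr$ to a singular cscK metric in the class $[\omega]$ on $X_0$. Do they converge as metric spaces, and is the limit homeomorphic to $X_0$?
\end{ques}

Let us describe what is known. For K\"ahler--Einstein metrics, Donaldson and Sun \cite{DS} proved that noncollapsed polarized limits are homeomorphic to normal projective varieties. This theorem underlies the metric compactification of their moduli spaces. Liu and Sz\'ekelyhidi \cite{LS} extended it to metrics with Ricci curvature bounded below. For singular metrics with such a bound, see Sz\'ekelyhidi \cite{Sz} and Guo--Song--Sturm \cite{GSS}. The lower Ricci bound is essential in these works, and the cscK equation does not supply one. Compactness theorems for cscK metrics \cite{TV,CW} use instead bounds on the Sobolev constant and on $\int|\Rm|^n$. The latter is topological on surfaces, for which see also the recent paper \cite{Surf}. For $n\geq3$ it is not, and it permits only isolated orbifold points in the limit.

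In arbitrary dimension the closest result is due to Pan, T\^o and Trusiani \cite{PTT}. They proved that if the K-energy of $(X_0,\omega)$ is coercive, then the nearby fibers carry cscK metrics with uniformly bounded potentials, which subconverge smoothly over $\Xr$ to a singular cscK metric. (For existence on general klt varieties see \cite{Liu}.) The estimates of Guo--Phong--Song--Sturm \cite{GPSS} and Guedj--T\^o \cite{GT} bound the diameters and give Gromov--Hausdorff precompactness. These results leave open whether a singular point of $X_0$ opens up into a set of positive diameter in the limit, whether distinct points are identified, and whether tangent cones are cones.

To state our answer, fix a smooth Hermitian metric on a Cartier multiple of $K_{\cX/\mathbb D}$. It induces volume forms $\mu_t$ on the fibers, which we normalize to have mass one. Let $0\neq t_i\to0$, $X_i=X_{t_i}$, $\mu_i=\mu_{t_i}$ and $V=\int_{X_i}\omega^n$. Let
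\[
\omega_i=\omega+\ddb\vp_i,\qquad \sup\vp_i=0,\qquad \omega_i^n=Ve^{F_i}\mu_i,
\]
be cscK metrics on $X_i$. We call a point of a metric space \emph{regular} if $\bR^{2n}$ is one of its tangent cones.

\begin{thm}\label{main}
If the entropies $\int_{X_i}F_ie^{F_i}d\mu_i$ are bounded, then $\omega_i\geq c\,\omega$ with $c>0$ independent of $i$, and the following hold along a subsequence.
\begin{enumerate}
\item[(a)] The $\omega_i$ converge smoothly over $\Xr$ to a cscK metric $\omega_\infty$ with bounded potential and $\int_{\Xr}\omega_\infty^n=V$.
\item[(b)] The $(X_i,\omega_i)$ converge in the Gromov--Hausdorff sense to the metric completion $Z$ of $(\Xr,\omega_\infty)$. The identity of $\Xr$ extends to a homeomorphism $Z\to X_0$.
\item[(c)] The convergence is noncollapsed. Every tangent cone of $Z$ is an $\mathrm{RCD}(0,2n)$ metric cone, whose regular set is open and is a Ricci-flat K\"ahler manifold.
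\item[(d)] The regular set of $Z$ is exactly $\Xr$. Its complement has Hausdorff dimension at most $2n-4$.
\end{enumerate}
\end{thm}

\begin{cor}\label{coer}
If the K-energy of $(X_0,\omega)$ is coercive, then (a)--(d) hold for the cscK metrics of \cite{PTT}.
\end{cor}

The entropy hypothesis is necessary, and it can be put in several forms.

\begin{thm}\label{equiv}
For cscK metrics $\omega_i$ as above, the following conditions are equivalent:
\begin{enumerate}
\item $\lim_{k\to\infty}\sup_i\int_{\{F_i>k\}}e^{F_i}d\mu_i=0$;
\item the entropies are bounded;
\item $\|\vp_i\|_0$ is bounded;
\item every subsequence has a further subsequence which converges smoothly over $\Xr$ to a K\"ahler metric of volume $V$;
\item every subsequence has a further subsequence satisfying (a)--(d).
\end{enumerate}
\end{thm}

We add three comments.
\begin{enumerate}
\item The implication $(4)\Rightarrow(5)$ answers Question \ref{q} affirmatively. Theorem \ref{main} comes from $(2)\Rightarrow(5)$, and Corollary \ref{coer} from $(3)\Rightarrow(5)$.
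\item The proof runs $(3)\Rightarrow(2)\Rightarrow(1)\Rightarrow(3)$ and $(5)\Rightarrow(4)\Rightarrow(1)\Rightarrow(5)$. The first cycle is essentially contained in \cite{CC,PTT}. The new part is the last arrow.
\item We do not prove a pointwise Ricci bound. Nor do we treat non-smoothable varieties, or sequences for which no algebraic limit is given.
\end{enumerate}

The estimates behind these theorems do not refer to a family. Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n\geq2$ and volume $V$. Let $\mu$ be a smooth volume form of mass one, and put $\chi=-\ddb\log\mu$. We say that $(X,\omega,\mu)$ is \emph{$\Lambda$-bounded}, where $\Lambda\geq1$, if
\begin{enumerate}
\item[(H1)] $\int_Xe^{-2\xi/\Lambda}d\mu\leq\Lambda$ for every $\omega$-psh function $\xi$ with $\sup\xi=0$;
\item[(H2)] $-\Lambda\omega\leq\chi\leq\Lambda\omega$;
\item[(H3)] the bisectional curvature of $\omega$ is at most $\Lambda$.
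\end{enumerate}
No lower curvature bound is required. Write $\omega_\xi=\omega+\ddb\xi$ and $\MA(\xi)=\omega_\xi^n/V$. A K\"ahler metric $\omega_\vp$ with scalar curvature $R$ and $\sup\vp=0$ solves
\begin{equation}\label{sys}
\MA(\vp)=e^F\mu,\qquad \Delta_\vp F=\tr_\vp\chi-R.
\end{equation}
Fix a smooth function $\Phi$ with $1\leq\Phi(t)\leq1+|t|$ and $\Phi(t)\to\infty$ as $|t|\to\infty$. We assume
\begin{equation}\label{hyp}
|R|\leq E,\qquad \int_X\Phi(F)e^Fd\mu\leq E.
\end{equation}
For $\Phi(t)=\sqrt{1+t^2}$ the second condition is an entropy bound. Constants $C,c>0$ depend only on $n,\Lambda,E,\Phi$ and on any displayed subscripts, and may vary between occurrences.

\begin{thm}[Theorems \ref{c0} and \ref{kato}]\label{t:est}
On a $\Lambda$-bounded triple, \eqref{hyp} implies
\[
\|\vp\|_0+\|F\|_0+\|\tr_\vp\omega\|_0+\big\||\nabla F|_\vp\big\|_0
+\big\|(1-\Delta_\vp)^{-1}|\Ric(\omega_\vp)|_\vp^2\big\|_0\leq C.
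\]
\end{thm}

The last term is our replacement for a Ricci bound. It places these metrics in the strong Kato class of Carron, Mondello and Tewodrose \cite{CMT1}, and it gives a Bishop--Gromov inequality.

\begin{thm}[Corollary \ref{bg}]
Under the same assumptions, the balls of $\omega_\vp$ satisfy
\[
r^{-2n}\vol B(x,r)\leq e^{Cr^{1/4}}\,r_1^{-2n}\vol B(x,r_1),\qquad 0<r_1\leq r\leq1.
\]
\end{thm}

To identify the limit we use one more auxiliary Monge--Amp\`ere equation, at every scale.

\begin{thm}[Theorem \ref{dist}]
Under the same assumptions, for each $0<s\leq1/(2\Lambda)$ there is a K\"ahler metric $\omega_s\in[\omega]$ with $\Ric(\omega_s)\geq-\omega_s/s$, such that $d_{\omega_s}(x,y)<c\sqrt s$ implies $d_{\omega_\vp}(x,y)\leq C\sqrt s$.
\end{thm}

The paper is arranged as follows. Section 2 bounds $F$ and $\vp$ and derives a Sobolev inequality. Section 3 bounds $\tr_\vp\omega$ in every $L^p$. Section 4 completes the proof of Theorem \ref{t:est}. Section 5 compares the distances. Section 6 proves (a), (b) and Theorem \ref{equiv}, apart from (c) and (d), which are proved in Section 7.

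\medskip
\noindent\emph{Conventions.} We put $\Delta f=g^{i\bar j}f_{i\bar j}$ and $\langle\nabla f,\nabla h\rangle=\operatorname{Re}g^{i\bar j}f_ih_{\bar j}$. The Riemannian metric of a K\"ahler form is scaled so that these are its Laplacian and inner product. In Sections 2--4, the symbols $\Delta$, $\nabla$, $\Ric$ and all norms refer to $\omega_\vp$, integrals are taken against $\nu=\MA(\vp)$ unless another measure is shown, and $\tau=\tr_\vp\omega$. In those sections all potentials have supremum zero. All auxiliary equations are solvable by the theorems of Aubin and Yau \cite{Yau}.

\section{Integrability of the volume ratio and $C^0$ bounds}

The aim of this section is the following estimate.

\begin{thm}\label{c0}
If $(X,\omega,\mu)$ is $\Lambda$-bounded and \eqref{hyp} holds, then $\|F\|_0+\|\vp\|_0\leq C$.
\end{thm}

On a fixed manifold this is \cite[Section 5]{CC}, and for cscK metrics of bounded entropy in families it is in \cite{PTT}. We use the auxiliary equation and the test function of \cite{CC}. Their Alexandrov estimate needs uniform coordinate charts, and we replace it by Lemma \ref{cmp}. We rely on the uniform version of Ko\l odziej's estimate.

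\begin{lem}[{\cite[Theorem A]{DGG}}]\label{kol}
Assume (H1). If $\MA(\xi)=f\mu$ and $\|f\|_{L^2(\mu)}\leq B$, then $\|\xi\|_0\leq C(n,\Lambda,B)$.
\end{lem}

\begin{lem}\label{cmp}
Let $\xi,\psi$ be K\"ahler potentials, $\MA(\xi)=e^G\mu$, and $0\leq\delta\leq\frac12$. There is a point $x_0$ at which $\MA(\xi)\geq\delta^n\MA(\psi)$, and for which
\[
\|\xi\|_0\leq\Lambda G(x_0)+\delta\|\psi\|_0+C.
\]
\end{lem}

\begin{proof}
Solve $\MA(\rho)=e^{-\xi/\Lambda}\mu/\int e^{-\xi/\Lambda}d\mu$. The denominator lies in $[1,\Lambda]$, and $\|\rho\|_0\leq C$ by (H1) and Lemma \ref{kol}. Let $x_0$ be a minimum point of $\xi-\frac12\rho-\delta\psi$. There we have $\omega_\xi\geq\frac12\omega_\rho+\delta\omega_\psi$. This gives the first assertion. It also gives $e^G\geq2^{-n}\Lambda^{-1}e^{-\xi/\Lambda}$ at $x_0$, that is, $-\xi(x_0)\leq\Lambda G(x_0)+C$. Since $\rho,\psi\leq0$, minimality yields $\xi\geq\xi(x_0)+\frac12\rho+\delta\psi$ on $X$.
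\end{proof}

\begin{proof}[Proof of Theorem \ref{c0}]
Put $M=\max(1,\sup F)$, and let $\psi$ solve
\begin{equation}\label{aux}
\MA(\psi)=\frac{\Phi(F)\,\nu}{\int\Phi(F)}.
\end{equation}
The denominator lies in $[1,E]$, so the density of $\MA(\psi)$ with respect to $\mu$ is at most $e^{2M}$. Lemma \ref{cmp} with $\xi=\psi$ and $\delta=0$ gives $\|\psi\|_0\leq CM$.

Next apply the lemma with $\xi=\vp$ and $0<\delta\leq\frac12$. At $x_0$ we get $\Phi(F)\leq E\delta^{-n}$, so $F(x_0)\leq C_\delta$. Therefore
\begin{equation}\label{sublin}
\|\vp\|_0\leq C_\delta+C\delta M.
\end{equation}

Let $A=\Lambda+1$. By \eqref{sys}, (H2) and the arithmetic-geometric mean inequality,
\[
\Delta(\pm F+\delta\psi-A\vp)\geq\delta\tr_\vp\omega_\psi-C\geq\delta n\big(\Phi(F)/E\big)^{1/n}-C.
\]
Hence $|F|\leq C_\delta$ at a maximum point of either test function. Using \eqref{sublin}, we obtain on all of $X$
\[
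\pm F\leq C_\delta+\delta\|\psi\|_0+A\|\vp\|_0\leq C_\delta+C\delta M.
\]
Choose $\delta$ with $C\delta\leq\frac12$. This bounds $M$, and then $|F|$ and $|\vp|$.
\end{proof}

The bound on $F$ gives a Sobolev inequality for $\omega_\vp$ itself. This is a special case of results in \cite{GPSS,GT}, and we include a short proof. We use the elementary inequality
\begin{equation}\label{hardy}
\int\frac{-\Delta y}{y}\,w^2\leq\int|\nabla w|^2\qquad(y>0),
\end{equation}
which follows by integrating by parts and completing a square.

\begin{prop}\label{sob}
Assume (H1) and $\|F\|_0\leq B$, and put $\kappa=\frac{2n}{2n-1}$. Then
\[
\|w^2\|_{L^\kappa(\nu)}\leq C(n,\Lambda,B)\int(|\nabla w|^2+w^2).
\]
\end{prop}

\begin{proof}
Let $W\geq0$ be smooth with $\int W^{2n}\leq1$. Solve $\MA(\psi)=a(W^n+1)\nu$, where the normalizing constant $a$ lies in $[\frac12,1]$. By Lemma \ref{kol} both $\psi$ and $\vp$ are bounded. So $y=1+\sup(\psi-\vp)-(\psi-\vp)$ satisfies $1\leq y\leq C$, and
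\[
-\Delta y=\tr_\vp\omega_\psi-n\geq na^{1/n}W-n\geq W-n.
\]
By \eqref{hardy}, $\int Ww^2\leq C\int(|\nabla w|^2+w^2)$. Take the supremum over $W$.
\end{proof}

Let $H_t=e^{t\Delta}$. Since $\nu$ has mass one, the Sobolev inequality has the standard consequences
\begin{equation}\label{diam}
\nu(B(x,1))\geq c,\qquad \operatorname{diam}(X,\omega_\vp)\leq C,\qquad \|H_tf\|_0\leq C_t\int|f|.
\end{equation}

\section{The volume ratio and $L^p$ bound of $\tr_\vp\omega$}

In \cite{CC} the quantity estimated is $\tr_\omega\omega_\vp$, and this uses a lower curvature bound for $\omega$. We estimate the opposite trace. The device of weighting by a function of $F$ and integrating its Hessian by parts is taken from \cite[Section 3]{CC}.

\begin{thm}\label{lp}
Under the assumptions of Theorem \ref{c0}, $\int\tau^p\leq C_p$ for every $p\geq1$.
\end{thm}

\begin{proof}
By (H3), the Chern--Lu inequality reads
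\begin{equation}\label{cl}
\Delta\tau\geq\frac{|\nabla\tau|^2}{\tau}+\langle\Ric,\omega\rangle-\Lambda\tau^2.
\end{equation}
Let $A=\Lambda+1$ and $u=F-A\vp+\|F\|_0$, so that $0\leq u\leq C$. Since $\Ric=\chi-\ddb F$, (H2) gives
\[
\Ric\geq-A\omega_\vp-\ddb u,\qquad\Delta u\geq\tau-C.
\]
It matters that the same function occurs in both inequalities. For $a>2$ to be chosen, put $Q=\log\tau+e^{au}$. Then
\begin{equation}\label{dq}
\Delta Q\geq-\frac{\langle\ddb u,\omega\rangle}{\tau}+a^2e^{au}|\nabla u|^2+(a-\Lambda)\tau-C_a.
\end{equation}
In a unitary frame for $\omega_\vp$, the equation $d\omega=0$ gives $\sum_j\nabla_{\bar j}\omega_{j\bar i}=\tau_{\bar i}$. Hence
\[
-\int\frac{e^{pQ}}{\tau}u_{i\bar j}\omega_{j\bar i}
=\int e^{pQ}\Big(u_i(\log\tau)_{\bar i}+u_i\frac{\omega_{j\bar i}}{\tau}(pQ-\log\tau)_{\bar j}\Big).
\]
The matrix $\omega_{j\bar i}/\tau$ has norm at most one, and $|\nabla\log\tau|\leq|\nabla Q|+ae^{au}|\nabla u|$. So the right side is at least
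\[
-\int e^{pQ}\big((p+2)|\nabla u||\nabla Q|+2ae^{au}|\nabla u|^2\big).
\]
Insert this and \eqref{dq} into $\int e^{pQ}(\Delta Q+p|\nabla Q|^2)=0$. We find
\[
\int e^{pQ}\Big(p|\nabla Q|^2-(p+2)|\nabla u||\nabla Q|+(a^2-2a)|\nabla u|^2+(a-\Lambda)\tau-C_a\Big)\leq0.
\]
Choose $a\geq\Lambda+1$ with $a^2-2a\geq(p+2)^2/(4p)$. The gradient terms then have a nonnegative sum. Since $\tau^p\leq e^{pQ}\leq C_p\tau^p$, we get $\int\tau^{p+1}\leq C_p\int\tau^p$. H\"older's inequality finishes the proof.
\end{proof}

\section{$C^1$ bound of the volume ratio and Kato bound of the Ricci curvature}

We now improve Theorem \ref{lp} to a pointwise bound, keeping the good term which contains the Ricci curvature.

\begin{thm}\label{kato}
Under the assumptions of Theorem \ref{c0}, we have $\tau+|\nabla F|^2\leq C$. Moreover the solution of $z-\Delta z=|\Ric|^2$ satisfies $0\leq z\leq C$.
\end{thm}

\begin{proof}
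We start from the cancellation found in \cite[Section 4]{CC}. For $S=e^{F/2}|\nabla F|^2$, Bochner's formula and $\Ric=\chi-\ddb F$ give
\begin{equation*}
\begin{split}
e^{-F/2}\Delta S={}&|F_{,ij}+\tfrac12F_iF_j|^2+|F_{i\bar j}|^2+\chi_{i\bar j}F_jF_{\bar i}\\
&+2\langle\nabla\Delta F,\nabla F\rangle+\tfrac12\Delta F\,|\nabla F|^2.
\end{split}
\end{equation*}
Put $Y=2e^{F/2}(\Delta F)\nabla F$. Then
\[
2e^{F/2}\langle\nabla\Delta F,\nabla F\rangle=\dv Y-2e^{F/2}(\Delta F)^2-S\Delta F.
\]
Since $|F|\leq C$ and $|\Delta F|\leq C(1+\tau)$, it follows that
\[
\Delta S\geq c|F_{i\bar j}|^2+\dv Y-C(1+\tau)(1+\tau+S).
\]
By \eqref{cl}, $\Delta\tau\geq-|F_{i\bar j}|\tau-C\tau^2$. Also $|\Ric|^2\leq2|F_{i\bar j}|^2+C\tau^2$. So $U=1+\tau+S$ satisfies, for a fixed $c_4>0$,
\begin{equation}\label{key}
\Delta U\geq c_4|\Ric|^2+\dv Y-C(1+\tau)U,\qquad|Y|^2\leq C(1+\tau)U^2.
\end{equation}
We have $\int\tau=n$ and $\int|\nabla F|^2=-\int F\Delta F\leq C$, hence $\int U\leq C$. Theorem \ref{lp} and Lemma \ref{moser} below give $U\leq C$.

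Now $|Y|\leq C$, and \eqref{key} becomes $\Delta U\geq c_4|\Ric|^2+\dv Y-C$. Integrating gives $\int z=\int|\Ric|^2\leq C$. The maximum principle gives $z\geq0$. The function $v=U+c_4z\geq1$ therefore satisfies $\Delta v\geq\dv Y-Cv$ and $\int v\leq C$. A second application of Lemma \ref{moser} gives $z\leq C$.
\end{proof}

\begin{lem}\label{moser}
Suppose $v\geq1$, $\Delta v\geq\dv Y-bv$ and $|Y|^2\leq bv^2$, where $\|b\|_{L^{4n}(\nu)}\leq B$. Then $\sup v\leq C_B\int v$.
\end{lem}

\begin{proof}
Testing with $v^{p-1}$, $p\geq2$, gives $\int|\nabla v^{p/2}|^2\leq p^2\int bv^p$. Put $\kappa'=\frac{4n}{4n-1}<\kappa$. Proposition \ref{sob} and H\"older's inequality yield $\|v^p\|_{L^\kappa}\leq C_Bp^2\|v^p\|_{L^{\kappa'}}$. Iterating with $p=2(\kappa/\kappa')^j$ gives $\sup v\leq C_B\|v\|_{L^{2\kappa'}}$. Interpolate the last norm between $L^1$ and $L^\infty$.
\end{proof}

Since $z=\int_0^\infty e^{-t}H_t|\Ric|^2dt$, the Cauchy--Schwarz inequality gives the Kato bound
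\begin{equation}\label{kt}
\sup_X\int_0^tH_s|\Ric|\,ds\leq C\sqrt t,\qquad0<t\leq1.
\end{equation}
By the Feynman--Kac formula and Khasminskii's lemma, \eqref{kt} implies
\begin{equation}\label{grad}
|\nabla H_tf|^2\leq(1+C\sqrt t)\,H_t|\nabla f|^2,\qquad0<t\leq c.
\end{equation}
Integral Ricci bounds were derived from a gradient bound on a Ricci potential by Tian and Zhang \cite{TZ}, for the Fano K\"ahler--Ricci flow. The conformal change in the next proof is that of \cite{CMT2}.

\begin{cor}\label{bg}
For $x\in X$ and $0<r_1\leq r\leq1$,
\begin{gather}
r^{-2n}\vol B(x,r)\leq e^{Cr^{1/4}}r_1^{-2n}\vol B(x,r_1),\label{mono}\\
cVr^{2n}\leq\vol B(x,r)\leq Cr^{2n},\qquad\int_{B(x,r)}|\Ric|^2d\!\vol\leq Cr^{2n-2}.\label{morrey}
\end{gather}
\end{cor}

\begin{proof}
Let $g$ be the Riemannian metric of $\omega_\vp$, and put
\[
m=2n,\quad q=m+r^{1/4},\quad a=\frac{(m-2)(q-2)}{q-m},\quad\zeta=1+\sqrt r\,z,\quad h=\frac{\log\zeta}{a}.
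\]
Then $2\leq a\leq Cr^{-1/4}$ and $0\leq h\leq C\sqrt r$. The $q$-dimensional Bakry--\'Emery tensor of the metric $e^{2h}g$ with the measure $e^{2h}\vol_g$ is
\[
\Ric_g-(\Delta h)g-a\,dh\otimes dh\geq\Ric_g-\frac{\Delta\zeta}{a\zeta}g
\geq\Big(-C|\Ric|+\frac{\sqrt r(|\Ric|^2-z)}{a\zeta}\Big)g.
\]
This is at least $-Cr^{-3/4}e^{2h}g$. The new distances and measure differ from the old by factors at most $e^{C\sqrt r}$. So for $r/2\leq r_1\leq r$ the weighted Bishop--Gromov inequality \cite{Q} gives
\[
\frac{\vol B(x,r)}{\vol B(x,r_1)}\leq e^{C\sqrt r}\Big(\frac r{r_1}\Big)^q\leq e^{Cr^{1/4}}\Big(\frac r{r_1}\Big)^m.
\]
Multiplying over dyadic scales proves \eqref{mono}.

The upper volume bound follows by letting $r_1\to0$. The lower one follows by taking $r=1$ and using \eqref{diam}. Finally, \eqref{hardy} with $y=1+z$ gives $\int|\Ric|^2w^2\leq C\int(|\nabla w|^2+w^2)$. Take for $w$ a cutoff function of $B(x,r)$.
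\end{proof}

\section{The distance function in terms of the volume ratio}

This section uses only (H2) and the bounds on $F$ and $\vp$. For $0<s\leq1/(2\Lambda)$, let $\psi_s$ solve
\begin{equation}\label{smooth}
\MA(\psi_s)=\exp\Big(\frac{\psi_s-\vp}{s}+\Lambda\vp\Big)\mu,\qquad\omega_s=\omega+\ddb\psi_s.
\end{equation}
This is one step of a twisted Ricci iteration in the sense of \cite{Rub}. Its Ricci form is
\begin{equation}\label{rics}
\Ric(\omega_s)=\chi+\Lambda\omega+\Big(\frac1s-\Lambda\Big)\omega_\vp-\frac{\omega_s}{s}\geq\frac{\omega_\vp}{2s}-\frac{\omega_s}{s}.
\end{equation}
The maximum principle applied to $\psi_s-\vp$ gives
\begin{equation}\label{close}
|\psi_s-\vp|\leq s\|F-\Lambda\vp\|_0\leq Cs,\qquad C^{-1}\mu\leq\MA(\psi_s)\leq C\mu.
\end{equation}

\begin{thm}\label{dist}
There is $r_0=r_0(n)>0$ such that $d_{\omega_s}(x,y)<r_0\sqrt s$ implies $d_{\omega_\vp}(x,y)\leq C\sqrt s$.
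\end{thm}

We have no uniform pointwise comparison between these metrics. Instead we show that their balls at neighboring scales overlap, and then sum over the scales.

Put $\gamma_s=\omega_s/s$, so that $\Ric(\gamma_s)\geq-\gamma_s$. In this section $\Delta$ and the norms refer to $\gamma_s$. We write $D_s$ and $B_s$ for its distance and balls, and
\[
G_s=(1-\Delta)^{-1}=\int_0^\infty e^{-t}e^{t\Delta}dt.
\]
There are constants $C$ and $\rho\geq1$, depending only on $n$, such that
\begin{equation}\label{res}
|\nabla G_sf|\leq C\|f\|_0,\quad|G_s\dv Y|\leq C\|Y\|_0,\quad G_s(1_{X\setminus B_s(x,\rho)})(x)\leq\tfrac14.
\end{equation}
These are standard consequences of the Li--Yau estimates \cite{LY}, and they need no lower volume bound. The first two follow from
\[
\int\big(|\nabla_xp_t(x,y)|+|\nabla_yp_t(x,y)|\big)dy\leq C(1+t^{-1/2})
\]
for the heat kernel $p_t$. The third follows from its Gaussian upper bound.

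\begin{lem}\label{overlap}
There are $r_0=r_0(n)\in(0,1)$ and a uniform $\theta\in(0,1)$ such that $B_s(x,r_0)\subset B_{s'}(x,3\rho)$ whenever $\theta\leq s'/s\leq\theta^{-1}$.
\end{lem}

The proof controls the variation of the Laplacian by two Bochner formulas. A similar device is used for the Ricci flow by Bamler and Zhang \cite{BZ}.

\begin{proof}
First we claim that for every smooth $h$,
\begin{equation}\label{hess}
G_s|\ddb h|^2\leq C(\|h\|_0+\|\Delta h\|_0)^2.
\end{equation}
Indeed, $h=G_s(h-\Delta h)$, so \eqref{res} bounds $\nabla h$. Bochner's formula gives
\[
|\ddb h|^2\leq\Delta|\nabla h|^2+|\nabla h|^2-2\dv(\Delta h\,\nabla h)+2(\Delta h)^2.
\]
Apply $G_s$, and use $G_s\Delta=G_s-1$ and \eqref{res}. This proves the claim.

By the implicit function theorem, $\psi_s$ is smooth in $s$. Differentiating \eqref{smooth}, we see that $\dot\psi=\partial_s\psi_s$ solves $(1-\Delta)\dot\psi=(\psi_s-\vp)/s$. By \eqref{close}, $|\dot\psi|+|\Delta\dot\psi|\leq C$.

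Fix a smooth $f$ with $0\leq f\leq1$, and put $h_s=G_sf$. Then $|h_s|,|\Delta h_s|\leq1$. Since $s\partial_s\gamma_s=\ddb\dot\psi-\gamma_s$, we have
\[
s\partial_sh_s=G_s\big(\Delta h_s-\langle\ddb\dot\psi,\ddb h_s\rangle\big).
\]
The Cauchy--Schwarz inequality and \eqref{hess} give $|s\partial_sh_s|\leq C$. Choose $\theta$ so that $|h_s-h_{s'}|\leq\frac18$ in the stated range.

Suppose $D_{s'}(x,y)\geq3\rho$. Take $f=1$ on $B_{s'}(x,\rho)$ and $f=0$ on $B_{s'}(y,\rho)$. By \eqref{res}, $h_{s'}(x)-h_{s'}(y)\geq\frac12$, so $h_s(x)-h_s(y)\geq\frac14$. The gradient bound in \eqref{res} now gives $D_s(x,y)\geq r_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dist}]
Let $f$ be $1$-Lipschitz for $\omega_\vp$. As in Y.~Li's argument on a fixed manifold \cite{YL}, we bound its energy by a trace:
\[
|\nabla f|^2\leq\tr_{\gamma_s}\omega_\vp=ns+\Delta(\vp-\psi_s).
\]
Let $B=B_s(x,3\rho)$. By \cite{ChCo} there is a cutoff function with bounded Laplacian, equal to one on $B$ and supported in $B_s(x,6\rho)$. Integrate against it and use \eqref{close} and volume doubling. This shows that the average of $|\nabla f|^2$ on $B$ is at most $Cs$. By Buser's Poincar\'e inequality \cite{Bu} and \eqref{close}, there is a constant $f_B$ with
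\begin{equation}\label{poin}
\int_B|f-f_B|^2d\mu\leq Cs\,\mu(B).
\end{equation}

Suppose $D_s(x,y)<r_0$. The sets $B_s(x,r_0)$, $B_s(y,r_0)$ and $B_{\theta s}(x,r_0)$ lie in $B$, and each has measure at least $c\mu(B)$. For the first two this is doubling. For the third, Lemma \ref{overlap} and doubling give
\[
\mu(B_{\theta s}(x,r_0))\geq c\mu(B_{\theta s}(x,3\rho))\geq c\mu(B_s(x,r_0)).
\]
Let $a_s(x)$ be the $\mu$-average of $f$ on $B_s(x,r_0)$. By \eqref{poin},
\begin{equation}\label{tele}
|a_s(x)-a_s(y)|+|a_s(x)-a_{\theta s}(x)|\leq C\sqrt s.
\end{equation}

We claim that $a_s(x)\to f(x)$ as $s\to0$; no uniform rate is needed. Let $T=\tr_{\omega_s}\omega_\vp$, and let $K$ bound the bisectional curvature of the fixed smooth metric $\omega_\vp$. The Chern--Lu inequality and \eqref{rics} give
\[
\Delta_{\omega_s}\log T\geq\Big(\frac1{2ns}-K\Big)T-\frac1s.
\]
Hence $T\leq4n$ for all sufficiently small $s$. So $B_s(x,r_0)$ shrinks to $x$, which proves the claim.

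Summing \eqref{tele} over the scales $\theta^js$ gives $|f(x)-a_s(x)|\leq C\sqrt s$, and likewise at $y$. Thus $|f(x)-f(y)|\leq C\sqrt s$. Take $f=d_{\omega_\vp}(x,\cdot)$.
\end{proof}

\section{The Gromov--Hausdorff limit and the central fiber}

We return to a klt degeneration and cscK metrics $\omega_i$, with distance functions $d_i$. The goal of this section is the following statement.

\begin{thm}\label{gh}
Condition (1) of Theorem \ref{equiv} implies $\|\vp_i\|_0\leq C$ and $\omega_i\geq c\,\omega$. It also implies (a) and (b) along a subsequence.
\end{thm}

First we check that the preceding sections apply. The triples $(X_i,\omega,\mu_i)$ are $\Lambda$-bounded with a common $\Lambda$. Condition (H3) holds because bisectional curvature decreases in complex submanifolds. Condition (H2) holds because $\chi$ is the restriction of a smooth form on $\cX$. For (H1) we use two known facts about klt degenerations \cite{DGG,PTT}. There are $a>0$ and $p>1$ such that for all small $t$, and all $\omega$-psh $\xi$ on $X_t$ with $\sup\xi=0$,
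\begin{equation}\label{fam}
\int_{X_t}e^{-a\xi}\omega^n\leq C,\qquad\int_{X_t}\Big(\frac{\mu_t}{\omega^n}\Big)^p\omega^n\leq C.
\end{equation}
The second bound also holds before $\mu_t$ is normalized, so the normalizing constants are bounded above and below. H\"older's inequality gives (H1).

The scalar curvature of $\omega_i$ is $nV^{-1}\int\chi\wedge\omega^{n-1}$, which is bounded. The mass of $\{F_i<-k\}$ for $\nu_i=e^{F_i}\mu_i$ is at most $e^{-k}$. So condition (1) says that the laws of $F_i$ under $\nu_i$ are tight. Hence \eqref{hyp} holds for a single, slowly growing $\Phi$. All the estimates of Sections 2--5 are therefore uniform in $i$.

We shall use the following theorem, which extends \cite{DS}.

\begin{thm}[Liu--Sz\'ekelyhidi {\cite[Theorem 1.1 and its proof]{LS}}]\label{ls}
Let $(M_i,\alpha_i)$ be compact K\"ahler $n$-folds, with $\alpha_i$ the curvature of a Hermitian line bundle $L_i$. Assume uniform lower bounds on the Ricci curvature and volume, and a uniform upper bound on the diameter. Then there is $k\geq1$ such that, along a subsequence, $M_i$ converges to a Gromov--Hausdorff limit $M_\infty$, and the maps defined by $L^2$-orthonormal bases of $H^0(M_i,L_i^k)$ converge to a homeomorphism of $M_\infty$ onto a projective variety.
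\end{thm}

\begin{prop}\label{equi}
Assume (1). If $x_i,y_i\in X_i$ converge along a subsequence to the same point of $X_0$, then $d_i(x_i,y_i)\to0$ along that subsequence.
\end{prop}

\begin{proof}
Suppose instead that $d_i(x_i,y_i)\geq\eps$ along a further subsequence. Fix $s$ with $C\sqrt s<\eps$, where $C$ is from Theorem \ref{dist}. Let $\omega_{i,s}$ be given by \eqref{smooth} on $X_i$. The $\omega_{i,s}$-distance from $x_i$ to $y_i$ is then at least $r_0\sqrt s$.

These metrics are curvature forms on $\mathcal O(1)$, and $\Ric(\omega_{i,s})\geq-\omega_{i,s}/s$. Their diameters are bounded, by \eqref{close} and Proposition \ref{sob}. So Theorem \ref{ls} applies. For the resulting maps $T_i$, the points $T_i(x_i)$ and $T_i(y_i)$ have distinct limits.

The direct image of $\mathcal O_{\cX}(k)$ is free near $0\in\mathbb D$; choose a basis $\sigma_0,\dots,\sigma_l$. It restricts to a basis of $H^0(X_t,\mathcal O(k))$ for small $t\neq0$. It remains linearly independent on $X_0$, because a section vanishing on $X_0$ is divisible by $t$. It has no common zero, so it defines a continuous map $T$ to $\bP^l$ on a neighborhood of $X_0$ in $\cX$.

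By \eqref{close}, the $L^2$ norms defining $T_i$ are uniformly equivalent to those given by the Fubini--Study metric and $\mu_i$. Hence the Gram matrices of the $\sigma_j$ are bounded. They are uniformly positive definite, as one sees by integrating near a smooth point of $X_0$. Thus $T_i=A_i\circ T$, with $A_i$ in a compact subset of $GL(l+1,\mathbb C)$. It follows that $T_i(x_i)$ and $T_i(y_i)$ have the same limit, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gh}]
The two uniform bounds are contained in Theorem \ref{t:est}.

\emph{Step 1: convergence over $\Xr$.} Near a point of $\Xr$ the family is a product. There $\omega_i\geq c\,\omega$ and $|F_i|\leq C$ make $\omega_i$ uniformly equivalent to $\omega$. By Theorem \ref{kato}, $F_i$ is then uniformly Lipschitz. The interior estimate of \cite{W} bounds $\vp_i$ in $C^{2,\alpha}$, and Schauder theory applied to \eqref{sys} bounds all higher derivatives. So a subsequence converges smoothly.

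The fibers all have the same $\omega$-volume. Hence the $\omega$-volume of $X_i$ in a small neighborhood of $X_0\setminus\Xr$ is small for large $i$. By \eqref{fam} and $F_i\leq C$, so is its $\omega_i$-volume. This proves (a).

\emph{Step 2: the limit space.} By flatness, $X_i\to X_0$ in the Hausdorff sense in $\bP^N$. We have $d_i\geq c\,d_{\bP^N}$. By Proposition \ref{equi} and compactness, for each $\eps>0$ there is $\delta>0$ such that, for large $i$, $d_{\bP^N}(x,y)<\delta$ implies $d_i(x,y)<\eps$. The Arzel\`a--Ascoli argument gives a subsequence and a continuous function $d$ on $X_0\times X_0$ such that
\[
d_i(x_i,y_i)\to d(x,y)\quad\text{whenever }x_i\to x,\ y_i\to y.
\]
Since $d\geq c\,d_{\bP^N}$, it is a metric inducing the usual topology of $X_0$. Moreover $(X_i,d_i)\to(X_0,d)$ in the Gromov--Hausdorff sense.

\emph{Step 3: there are no shortcuts through the singular set.} The set $\Xr$ is dense and connected. It remains to prove that on it $d$ equals the length distance $d_{\rm reg}$ of $\omega_\infty$. Step 1 gives $d\leq d_{\rm reg}$, with equality if $X_0$ is smooth.

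Otherwise, use defining polynomials of $X_0\setminus\Xr$ to choose an $\omega$-psh function $\xi\leq-1$ on $\bP^N$ which has logarithmic poles exactly on that set and is smooth elsewhere. Then $\ell=-\log(-\xi)$ satisfies
\[
\ddb\ell\geq\sqrt{-1}\partial\ell\wedge\bar\partial\ell-\omega.
\]
Regularizing $\xi$ and integrating against $\omega_i^{n-1}$ gives $\int|\nabla\ell|^2d\nu_i\leq n$. So $\eta_k=\min(1,\max(0,2+\ell/k))$ vanishes near $X_0\setminus\Xr$ and satisfies $\int|\nabla\eta_k|^2d\nu_i\leq n/k^2$.

Fix $p,q\in\Xr$, and points $p_i\to p$, $q_i\to q$ in $X_i$. Put $L=d_{\rm reg}(p,q)$ and $f=\min(d_{\rm reg}(p,\cdot),L)$. For fixed $k$ and large $i$, transport $f$ to the support of $\eta_k$ in $X_i$ by the smooth convergence, and set $f_i=\eta_kf$. Then $|\nabla f_i|\leq1+o(1)+L|\nabla\eta_k|$ as $i\to\infty$. By \eqref{grad} and \eqref{diam},
\[
\|\nabla H_tf_i\|_0\leq(1+C\sqrt t)\big(1+o(1)+C_tL/k\big).
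\]
The geometry is uniformly smooth on fixed balls around $p_i$ and $q_i$, and $0\leq f_i\leq L$. Hence $H_tf_i(q_i)-H_tf_i(p_i)\geq L-\eps(t)-o(1)$ for large $k$, where $\eps(t)$ is independent of $i,k$ and tends to zero with $t$. Let $i\to\infty$, then $k\to\infty$, then $t\to0$. We obtain $L\leq d(p,q)$, which proves (b).
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{equiv}]
Theorem \ref{gh} and Theorem \ref{local} below show that (1) implies (3), (5) and $\omega_i\geq c\,\omega$. Clearly (5) implies (4), and (2) implies (1) by Chebyshev's inequality.

Assume (4), and suppose (1) fails. Then along a subsequence $\nu_i\{F_i>k_i\}\geq\eps$ with $k_i\to\infty$. Pass to a further subsequence as in (4), and choose a compact subset of $\Xr$ carrying more than $1-\eps/2$ of the normalized limit volume. The $F_i$ are bounded near this set, which is a contradiction.

Finally assume (3). Up to an additive constant, the K-energy of a potential $\xi$ on $X_i$ is the entropy of $\MA(\xi)$ relative to $\mu_i$ plus the energy term $J_{-\chi}(\xi)$; see \cite[Section 5]{CC}. By (H2), $|J_{-\chi}(\xi)|\leq C\|\xi\|_0$. A cscK metric minimizes the K-energy \cite{BB}. Compare $\vp_i$ with the solution of $\MA(\xi)=\mu_i$, which has zero entropy and is bounded by Lemma \ref{kol}. This gives (2).
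\end{proof}

\section{Local structure of the limit}

It remains to study the limit at small scales.

\begin{thm}\label{local}
The limit in Theorem \ref{gh} satisfies (c) and (d).
\end{thm}

We use the following special case of the results of Carron, Mondello and Tewodrose.

\begin{thm}[\cite{CMT1}]\label{cmt}
Let $Y$ be a pointed Gromov--Hausdorff limit of closed $m$-manifolds which satisfy \eqref{kt} and $\vol B(x,r)\geq cr^m$ for $r\leq1$, with uniform constants. Then the volume measures converge to $\mathcal H^m$. Every tangent cone of $Y$ is a metric cone and an $\mathrm{RCD}(0,m)$ space. The points at which no tangent cone splits off $\bR^{k+1}$ form a set of Hausdorff dimension at most $k$.
\end{thm}

By \eqref{kt} and \eqref{morrey}, this applies to any pointed limit of $(X_i,\lambda_i\omega_i)$ with $\lambda_i\geq1$. Such limits include $Z$ and, by a diagonal argument, all its iterated tangent cones. If $\lambda_i\to\infty$, then \eqref{morrey} gives, in the rescaled metrics,
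\begin{equation}\label{flat}
\int_{B(x_i,r)}|\Ric|^2d\!\vol\leq Cr^{2n-2}\lambda_i^{-1}\to0\qquad\text{for each fixed }r.
\end{equation}
The next lemma is a version of Anderson's blow-up argument \cite{An}.

\begin{lem}\label{reg}
Let $Y$ be a pointed limit of $(X_i,\lambda_i\omega_i)$, $\lambda_i\geq1$, and let $p\in Y$ be regular. Then along a subsequence the K\"ahler structures converge smoothly near $p$. If $\lambda_i\to\infty$, the limit metric is Ricci-flat there.
\end{lem}

\begin{proof}
For cscK metrics, a curvature bound and noncollapsing give interior bounds on all derivatives of the curvature \cite{CW}. In view of \eqref{flat}, it suffices to bound the curvature near $p$.

Suppose there is no such bound. The usual point selection gives $y_i\to p$ with $K_i=|\Rm|(y_i)\to\infty$, and $|\Rm|\leq4K_i$ on $B(y_i,A_iK_i^{-1/2})$, where $A_i\to\infty$. After rescaling by $K_i$, a subsequence converges smoothly to a complete nonflat manifold $(Y',y')$. It is Ricci-flat by \eqref{flat}.

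Let $b$ be the volume of the Euclidean unit ball, and let $\eps>0$. Since $p$ is regular, volume convergence gives $r<\eps$ such that $\vol B(y_i,r)\geq(1-\eps)br^{2n}$ for large $i$, in the metric $\lambda_i\omega_i$. By \eqref{mono}, the volume ratio at $y_i$ is at least $e^{-C\eps^{1/4}}(1-\eps)b$ at all smaller radii. As $\eps$ is arbitrary, every ball of $Y'$ centered at $y'$ has at least Euclidean volume. The equality case of the Bishop--Gromov theorem makes $Y'$ flat, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
Part (c) follows from \eqref{morrey}, Theorem \ref{cmt} and Lemma \ref{reg}.

Points of $\Xr$ are regular by (a) and (b). Conversely, let $p\in Z$ be regular. By Lemma \ref{reg}, a neighborhood of $p$ is a complex manifold. The inclusions $X_i\subset\bP^N$ are holomorphic and uniformly Lipschitz, so their limit $Z\to X_0$ is holomorphic on that neighborhood. A holomorphic homeomorphism onto an open subset of a normal variety is biholomorphic. Hence $p\in\Xr$.

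For the dimension bound we follow Cheeger's slicing argument \cite{Ch}. By Theorem \ref{cmt}, it suffices to exclude non-Euclidean iterated tangent cones $\bR^{2n-k}\times C(W)$ with $k\leq3$. Suppose there is one, and take $k$ minimal. Let $\Pi$ be the projection to $\bR^{2n-k}$, and let $r$ be the radial function of $C(W)$. Tangent cones at points with $r>0$ split off one more line, so they are Euclidean. By Lemma \ref{reg}, the set $\{r>0\}$ is a Ricci-flat K\"ahler manifold, and the approximating sequence $(X_i,\lambda_i\omega_i,x_i)$ converges smoothly there.

Thus $W$ is a closed $(k-1)$-manifold. It is connected when $k\geq2$, since the cone is an RCD space. If $k=3$, then $W$ is orientable with curvature one, so $W=S^2$ and the cone is Euclidean. Two cases remain: $k=1$ with $W$ a point, and $k=2$ with $W$ a circle of length $2\pi\beta$, $0<\beta<1$.

On $B(x_i,10)$ choose smooth, uniformly Lipschitz maps $(\Pi_i,r_i)$ converging uniformly to $(\Pi,r)$. Gluing with a cutoff function, we may assume that they equal $(\Pi,r)$ on $\{\frac12\leq r\leq2,\ |\Pi|\leq2\}$, under the identifications given by the smooth convergence. For large $i$ and almost every $y$ with $|y|<1$, the set
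\[
\Sigma_{i,y}=\{\Pi_i=y,\ r_i\leq1\}
\]
is then a compact oriented $k$-manifold whose boundary is one copy of $W$. For $k=1$ this is impossible.

For $k=2$, the coarea formula and \eqref{flat} give values $y_i$ with $\int_{\Sigma_{i,y_i}}|\Ric|\to0$. So the holonomy of the canonical bundle around $\partial\Sigma_{i,y_i}$ tends to $1$. In the limit cone, the holonomy around this circle is complex linear, fixes $\bR^{2n-2}$, and rotates the normal plane by the angle $2\pi(1-\beta)$. Its complex determinant is $e^{\pm2\pi\sqrt{-1}\beta}\neq1$. This contradicts the smooth convergence along the circle, and (d) follows.
\end{proof}

\end{document}
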